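\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.05in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\bm}{\mathbf m}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[The maximum principle in higher codimension]{The maximum principle for the Riesz transform in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R^s\mu$ be the $s$-Riesz transform of a non-negative measure $\mu$ in $\R^d$ whose density is continuous and compactly supported. It is conjectured that
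$$
\sup_{\R^d}|R^s\mu|\le C(d,s)\sup_{\supp\mu}|R^s\mu|.
$$
The cases settled so far lie in $0<s<1$ and $d-1\le s<d$. We prove the inequality for $n\le s\le n+\eta(d)$ whenever $n\in[1,d-2]$ is an integer with $(n-3)(d-n-3)<8$. This covers $n=1,2,3,d-3,d-2$ in every dimension, and all integers if $d\le11$. For non-integer $s$ under the same restriction we prove a weaker form of the inequality, which gives the conjecture for quasiconvex supports, and we bound $\|R^s\mu\|^2_{L^2(\mu)}$ from below by the Wolff energy. The full conjecture remains open.
\end{abstract}
\maketitle

\section{Introduction}

For $0<s<d$ put $K_s(x)=x/|x|^{s+1}$ and $k_s(x)=|x|^{1-s}/(s-1)$, with $k_1(x)=-\log|x|$. A finite non-negative measure $\mu$ with compact support in $\R^d$ has the potential and the $s$-Riesz transform
$$
U^s_\mu(x)=\int k_s(x-y)\,d\mu(y),\qquad R^s\mu(x)=\int K_s(y-x)\,d\mu(y).
$$
Let $\M$ be the class of non-negative measures with continuous compactly supported density. If $\mu\in\M$, then $U^s_\mu\in C^1(\R^d)$ and $R^s\mu=\nabla U^s_\mu$. Our subject is the following problem, in the form given by Eiderman and Nazarov \cite{EN}.

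\begin{conjecture}\label{conj}
There is $C=C(d,s)$ such that for all $\mu\in\M$
\begin{equation}\label{mp}
\sup_{x\in\R^d}|R^s\mu(x)|\le C\sup_{x\in\supp\mu}|R^s\mu(x)|.
\end{equation}
\end{conjecture}

For $s=d-1$ this is the maximum principle for harmonic functions. For $d-1<s<d$ and smooth densities it is due to Eiderman, Nazarov and Volberg \cite{ENV}. In \cite{EN} the conjecture is proved for $0<s<1$, and for radial measures. That paper also shows that \eqref{mp} fails for signed measures, and for single components of $R^s\mu$ if $s<d-1$. The proof for $s<1$ uses the theorem of Prat and Tolsa \cite{PT} on reflectionless measures. It therefore depends on the positivity of a curvature-type three-point kernel, and this kernel changes sign when $s>1$ (see \cite{Fa}).

The lack of \eqref{mp} is the reason why \cite{ENV}, \cite{NToV} and \cite{JNRT} are confined to $s\ge d-1$. There has been recent progress on neighbouring questions. The preprint \cite{O} gives a solution of the David--Semmes problem for Ahlfors--David regular measures in higher codimension, and \cite{CLL} classifies reflectionless measures under extra assumptions at infinity. The measures that arise from Conjecture \ref{conj} satisfy no lower density bound and no such assumptions, and we do not use these works. We have not found \eqref{mp} in the literature for any $s\in[1,d-1)$, although curvature methods are available at $s=1$.

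Call $s$ \emph{admissible} if $1\le s\le d-1$ and
\begin{equation}\label{adm}
(s-3)(d-s-3)<8.
\end{equation}
Condition \eqref{adm} holds if $s\le3$, if $s\ge d-3$, and for every $s$ if $d\le11$.

Our main result, Theorem \ref{main} in Section \ref{sec3}, proves \emph{Conjecture \ref{conj} for $n\le s\le n+\eta(d)$, where $n\le d-2$ is any admissible integer}. The constant is uniform in this interval. In Section \ref{sec4} we treat all admissible non-integer $s$, but there we obtain \eqref{mp} only with the Lipschitz constant of $U^s_\mu|_{\supp\mu}$ on the right (Theorem \ref{lip}). This gives the conjecture for quasiconvex supports. Section \ref{sec5} shows that the constant cannot stay bounded as $s$ approaches an integer from below, and lists what we leave open.

These theorems rest on a substitute for the curvature identity, developed in Section \ref{sec2}. We write $\|R^s\mu\|^2_{L^2(\mu)}$ as the integral of a quadratic form in $\mu$ that is positive definite, although its kernel changes sign. For admissible non-integer $s$ this also yields
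\begin{equation}\label{wolff}
\int\!\!\int_0^\infty\Big(\frac{\mu(B(x,r))}{r^s}\Big)^2\,\frac{dr}r\,d\mu(x)\le C\int|R^s\mu|^2\,d\mu,\qquad\mu\in\M.
\end{equation}
Such lower bounds by the Wolff energy were obtained in \cite{MPV} for $s<1$ and in \cite{JNRT} for $s>d-1$.

Several ideas are borrowed. Our quadratic form is modelled on the monotonicity formula of Weiss \cite{W}; see \cite{FW} for versions of higher order. Proving positivity of a weighted form through its symbol on a cylinder is a method of Maz'ya, see \cite{MM}. Extracting flatness from homogeneity about many centres follows Naber and Valtorta \cite{NV}. The passage to a reflectionless limit comes from \cite{JN} and \cite{EN}. Lemma \ref{collapse} is a relative of the Collapse Lemma of \cite{JN}, and its proof uses entropy averages in the spirit of \cite{HS}.

We write $\theta_\mu(x,r)=\mu(B(x,r))/r^s$ and $\theta_\mu=\sup_{x,r}\theta_\mu(x,r)$. Unless stated otherwise, the positive constants $c,C$ depend on $d$, $s$ and the parameter $\kappa$ introduced below. They are locally uniform in admissible $s$ when $\kappa=0$, and in $\kappa\in(0,1)$ when $s$ is fixed. Where a number is assumed to be non-integer, they depend also on its distance to $\mathbb Z$. The notation $A\approx B$ means $cA\le B\le CA$.

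\section{A three-point inequality}\label{sec2}

In this section $\s\in\M$, $s$ is admissible, $0\le\kappa<1$ and $s+2\kappa<d$. Put
$$
\beta=s+\kappa,\quad\gamma=1-\kappa,\quad P=\frac{s+1}2,\quad N=\frac{d+1-s-2\kappa}2,\quad u=U_\s^{s+2\kappa},
$$
and define
$$
W(x)=\int\frac{\gamma\,(u(y)-u(x))-(y-x)\cdot\nabla u(y)}{|y-x|^{s+1}}\,d\s(y).
$$
The integral converges absolutely because $u$ is Lipschitz. The term with $u(y)-u(x)$ is antisymmetric in $x,y$, so
\begin{equation}\label{three}
\int W\,d\s=\int R^s\s\cdot R^{s+2\kappa}\s\,d\s.
\end{equation}

Fix $x$ and write $y=x+r\omega$, where $r=e^\rho$ and $(\rho,\omega)\in\R\times S^{d-1}$. Define $f=f_x$ on this cylinder by $|y-x|^{-\beta}d\s(y)=f\,d\rho\,d\omega$. It is bounded, vanishes for large $\rho$, and decays exponentially as $\rho\to-\infty$. For a function $F$ on the cylinder, $F_\ell$ is its projection to the spherical harmonics of degree $\ell$, and $\widehat F_\ell(\tau)$ is the Fourier transform of $F_\ell$ in $\rho$. We use the Sobolev norms
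$$
\|F\|_\alpha^2=\sum_{\ell\ge0}\int\Lambda^{2\alpha}\|\widehat F_\ell(\tau)\|^2_{L^2(S^{d-1})}\,d\tau,\qquad\Lambda=1+\ell+|\tau|,
$$
and normalize the Fourier transform so that $\|\cdot\|_0$ is the $L^2$ norm.

For a spherical harmonic $Y_\ell$ of degree $\ell$ and $0<\operatorname{Re}(\gamma+i\tau)<1$,
\begin{equation}\label{mellin}
\int\big(k_{s+2\kappa}(y-z)-k_{s+2\kappa}(z)\big)|z|^{\beta-d+i\tau}Y_\ell\big(\tfrac z{|z|}\big)\,dz=A_\ell(\tau)\,|y|^{\gamma+i\tau}Y_\ell\big(\tfrac y{|y|}\big),
\end{equation}
where, with $a=(\ell-\gamma)/2$ and a constant $c_0>0$,
$$
A_\ell(\tau)=c_0\,\frac{\Gamma(a-i\tau/2)\,\Gamma(a+P+i\tau/2)}{\Gamma(a+N-i\tau/2)\,\Gamma(a+P+N+i\tau/2)}.
$$
Indeed, for $1-s-2\kappa<\operatorname{Re}(\gamma+i\tau)<0$ and without the subtracted term, this is the classical formula for the Riesz potential of a homogeneous function. It follows from the Fourier transform of $|z|^{-\zeta}Y_\ell$ \cite[Ch.~IV, \S4]{SW}. The subtracted term matters only for $\ell=0$, where it gives the analytic continuation past the pole at $\gamma+i\tau=0$. The logarithmic case follows by continuity.

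\begin{lemma}\label{symbol}
For real $\tau\ne0$ and all $\ell$ we have $\tau\im A_\ell(\tau)\ge c\,\tau^2\Lambda^{-2N-2}$. If $\kappa=0$, then also $\tau\im A_1(\tau)\ge c\,\Lambda^{-2N-2}$.
\end{lemma}

\begin{proof}
We may assume $t=\tau/2>0$. Since $a+N>0$, the function $A_\ell$ has no real zeros, and Stirling's formula gives $|A_\ell|\ge c\Lambda^{-2N}$. Let $\Psi=\Gamma'/\Gamma$ and
$$
\chi(x)=\im\Psi(x+it)=\sum_{j\ge0}\frac t{(x+j)^2+t^2}.
$$
One value of $\arg A_\ell(\tau)$ is $\Phi=\int_a^{a+N}(\chi(x)-\chi(x+P))\,dx$. It suffices to show that $ct\Lambda^{-2}\le\Phi\le\pi-ct\Lambda^{-2}$.

For $x\ge a\ge-1/2$ every term of the series for $\chi(x)-\chi(x+P)$ is non-negative, because $P\ge1$. The terms with $\Lambda\le j\le2\Lambda$ are at least $ct\Lambda^{-3}$ each. This gives the lower bound.

Let $p=\max(P,N)$ and $q=\min(P,N)$. As $\Phi$ is symmetric in $P$ and $N$, it equals $\int_a^{a+q}\chi-I$, where $I=\int_{a+p}^{a+p+q}\chi\ge ct/\Lambda$. Since $a\ge-1/2$,
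$$
\int_a^{a+2}\chi=\arg(a+it)+\arg(a+1+it)\le\pi.
$$
This finishes the case $q\le2$. For $q>2$ it remains to prove that $\int_{a+2}^{a+q}\chi\le(1-c)I$.

We claim that $w\chi(w+\frac12)$ increases in $w>0$. Let $h(v)=\frac\pi2\cosh^{-2}\pi v$. For $\operatorname{Re}z>0$,
$$
\Psi(z+\tfrac12)=\int_\R\log(z+iv)\,h(v)\,dv,
$$
since both sides are $\log z+o(1)$ at $+\infty$ and have the derivative $\int_0^\infty e^{-zv}\frac{v/2}{\sinh(v/2)}\,dv$. Hence
$$
w\chi(w+\tfrac12)=\int_0^\infty w\arctan\frac vw\;\big(h(v-t)-h(v+t)\big)\,dv.
$$
The first factor increases in $w$ and the second is positive, which proves the claim.

With $b=a+\frac12\ge0$ and $M=(a+p-\frac12)\chi(a+p)$ we obtain
$$
\int_{a+2}^{a+q}\chi\le M\log\Big(1+\frac{q-2}{b+1}\Big),\qquad I\ge M\log\Big(1+\frac q{b+p-1}\Big).
$$
The ratio of the two fractions is at most $(q-2)(p-1)/q$. This number is less than $1$, because $4(P-2)(N-2)\le(s-3)(d-s-3)<8$. The fractions are bounded, so the ratio of the logarithms is at most $1-c$.

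Finally, if $\kappa=0$, then $-i\tau A_1(\tau)$ extends continuously to $\tau=0$ with a positive value. Its real part is $\tau\im A_1(\tau)$, and the last assertion follows.
\end{proof}

For real $F\in L^2$ put $\mathcal W(F)=\sum_\ell\int\tau\im A_\ell(\tau)\|\widehat F_\ell(\tau)\|^2d\tau$. We check that
\begin{equation}\label{spec}
W(x)=\mathcal W(f_x).
\end{equation}
If $\kappa>0$, let $g=r^{-\gamma}(u(y)-u(x))$. Then $W(x)=-\langle f,\partial_\rho g\rangle$. The map $f\mapsto g$ has an integrable kernel, invariant under shifts and rotations of the cylinder, and its symbol is $A_\ell(\tau)$ by \eqref{mellin}. So \eqref{spec} is Plancherel's theorem.

If $\kappa=0$, the pole of $A_1$ must be separated. Fix a smooth $\psi:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Split $R^s\s=R^-_r\s+R^+_r\s$, where
$$
R^-_r\s(x)=\int\psi\Big(\log\frac{|z-x|}r\Big)K_s(z-x)\,d\s(z).
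$$
Now put
\begin{equation}\label{g}
g=r^{-1}\big(u(y)-u(x)-(y-x)\cdot\nabla u(x)\big)=\mathcal Uf-\omega\cdot R^-_r\s(x).
\end{equation}
Taking $x=0$ and $z=e^{\rho'}\omega'$, the operator $\mathcal U$ has the kernel
$$
\frac{|z|^s}{|y|}\Big[k_s(y-z)-k_s(z)-\big(1-\psi(\rho'-\rho)\big)\,y\cdot K_s(z)\Big],
$$
which is integrable against $e^{|\rho-\rho'|/2}$. By \eqref{mellin} and analytic continuation, its symbol $\tilde A_\ell$ equals $A_\ell$ for $\ell\ne1$, and
$$
\tilde A_1(\tau)=A_1(\tau)-\frac{|S^{d-1}|}{i\tau d}\int\psi'(v)e^{i\tau v}\,dv.
$$
The $\tilde A_\ell$ are holomorphic for $|\im\tau|<1/2$. Stirling's formula gives
\begin{equation}\label{deriv}
|\tilde A_\ell'(\tau)|\le C\Lambda^{-2N-1},\qquad|\im\tau|\le1/4.
\end{equation}
Let $\mathcal Bf=\omega\cdot\partial_\rho R_r^-\s(x)$. This operator has the smooth kernel $-\psi'(\rho'-\rho)\,\omega\cdot\omega'$, and $\partial_\rho\mathcal U-\mathcal B$ has the symbol $i\tau A_\ell(\tau)$. Since again $W(x)=-\langle f,\partial_\rho g\rangle$, we get \eqref{spec}.

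Thus $W(x)$ measures how far $\s$ is from being homogeneous of degree $\beta$ about $x$. To use this, we smooth $\s$. Put
$$
G(x,r)=\int e^{-|x-z|^2/2r^2}d\s(z),\qquad D_yG=(x-y)\cdot\nabla_xG+r\partial_rG-\beta G,
$$
$$
V(y,r)=r^{-2\beta-d}\int\big(|D_yG|^2+r^2|\nabla_xD_yG|^2\big)e^{-|x-y|^2/2r^2}\,dx.
$$

\begin{lemma}\label{smooth}
Let $\f(\rho)>0$ satisfy $|\f'|\le\f/2$ and $|\f^{(j)}|\le C_j\f$ for all $j$. Then
$$
\int\f(\rho)^2\,V(y,e^\rho)\,d\rho\le C\|\f\,\partial_\rho f_y\|^2_{-N-1}.
$$
\end{lemma}

\begin{proof}
Put $x=y+r\xi$ and $\Phi_\xi(\rho,\omega)=e^{\beta\rho}e^{-|\xi-e^\rho\omega|^2/2}$. Then $r^{-\beta}G(y+r\xi,r)=\langle\Phi_\xi(\cdot-\rho),f_y\rangle$. Differentiating in $\rho$, we find
$$
\f(\rho)\,r^{-\beta}D_yG=\Big\langle\frac{\f(\rho)}{\f(\cdot)}\Phi_\xi(\cdot-\rho),\ \f\,\partial f_y\Big\rangle.
$$
At a point $(\rho',\omega)$, each derivative of the first entry is at most $C(1+|\xi|)^Ce^{-|\rho-\rho'|/2}$. By Schur's test and duality, the $L^2(d\rho)$ norm of the left side is at most $C(1+|\xi|)^C\|\f\,\partial f_y\|_{-N-1}$. The same holds for its gradient in $\xi$. Square these bounds and integrate against $e^{-|\xi|^2/2}d\xi$.
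\end{proof}

For any finite measure $\s$ let $E(r)=E_\beta(r)=r^{-2\beta-d}\int G(x,r)^3dx$. Comparing with $r^{-2\beta}\sum_Q\s(Q)^3$, where $Q$ runs over a grid of cubes of side $r$, we see that
\begin{equation}\label{E}
E_\beta(r)\approx r^{-2\beta}\int\s(B(y,r))^2\,d\s(y),\qquad E_\beta(r')\approx E_\beta(r)\ \text{ for }r\le r'\le2r.
\end{equation}

\begin{lemma}\label{heat}
Let $\s\in\M$ and $S(r)=\int V(y,r)\,d\s(y)$.

{\rm(a)} If $\beta$ is not an integer, then for all $x$ and $r$
$$
\int\big(|D_yG|^2+r^2|\nabla_xD_yG|^2\big)e^{-|x-y|^2/2r^2}d\s(y)\ge c\,G(x,r)^3.
$$
In particular, $E\le CS$.

{\rm(b)} If $n\le\beta\le n+\frac12$ for an integer $n$, then $|E'|\le CE$ and $4E'-E''\le CS$. Here primes denote derivatives in $\rho=\log r$.
\end{lemma}

\begin{proof}
Assume $\s\ne0$. Let $\bm$ and $\Sigma$ be the mean and the covariance matrix of $\xi=(y-x)/r$ under the probability measure $G^{-1}e^{-|\xi|^2/2}d\s(y)$, and let $T=\tr\Sigma$. Then
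$$
r\nabla G=G\bm,\qquad r^2D^2G=G(\Sigma-I+\bm\otimes\bm),\qquad r\partial_rG=G(T+|\bm|^2).
$$
So $D_yG=G\,(T-\beta-\bm\cdot(\xi-\bm))$, while $r\nabla_xD_yG$ differs from $-r^2D^2G\,\xi$ by a vector independent of $y$. Hence the integral in (a) is at least $G^3\mathcal D$, where, in the Hilbert--Schmidt norm,
$$
\mathcal D=(T-\beta)^2+\Sigma\bm\cdot\bm+\big\|(\Sigma-I+\bm\otimes\bm)\Sigma^{1/2}\big\|^2.
$$

If $\mathcal D\le1$, then $\|\Sigma\|\le C$ and
\begin{equation}\label{proj}
\tr\Sigma(\Sigma-I)^2=\|(\Sigma-I)\Sigma^{1/2}\|^2\le C\mathcal D.
\end{equation}
For $|\bm|\le1$ this is the triangle inequality. For $|\bm|>1$ let $e=\bm/|\bm|$. Multiplication on the left by the projection onto $e^\perp$ removes the term $\bm\otimes\bm$. The remaining row has norm $|(\Sigma-I)\Sigma^{1/2}e|\le C|\Sigma^{1/2}\bm|$.

Suppose $\mathcal D$ is small. By \eqref{proj}, each eigenvalue of $\Sigma$ is either at most $C\mathcal D$ or within $C\sqrt{\mathcal D}$ of $1$. The number of eigenvalues of the second kind is within $C\sqrt{\mathcal D}$ of $\beta$. For non-integer $\beta$ this forces $\mathcal D\ge c$, which proves (a). In case (b) that number is $n$. Since $2v-v^2\le\min(1,2v)$, we get
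\begin{equation}\label{alg}
T-\beta-\tr(\Sigma^2-\Sigma)=\tr(2\Sigma-\Sigma^2)-\beta\le C\mathcal D.
\end{equation}
The left side never exceeds $d$, so \eqref{alg} holds also when $\mathcal D$ is not small.

Put $t=r^2$ and $F=t^{-d/2}G=e^L$, so that $\partial_tF=\frac12\Delta F$. Write $A=\Delta L$, $B=|\nabla L|^2$ and $J=\int F^3dx$. Integration by parts gives
$$
\int F^3(A+3B)=0,\qquad\int F^3|D^2L|^2=\int F^3\big(A^2+3AB-3D^2L\,\nabla L\cdot\nabla L\big),
$$
and $\partial_tJ=\int F^3A$. In the same way,
$$
\partial_t^2J=\int F^3\big(2A^2+3AB+|D^2L|^2\big)=\int F^3\big(A^2+2|D^2L|^2+3D^2L\,\nabla L\cdot\nabla L\big).
$$
Substitute $tD^2L=\Sigma-I$, $\sqrt t\,\nabla L=\bm$ and $E=t^{d-\beta}J$. With $[X]=r^{-2\beta-d}\int G^3X\,dx$, these identities become $[T]=dE-3[|\bm|^2]$ and
$$
E'=2[T-\beta],\qquad E''=4\big[(T-\beta)^2+2\tr(\Sigma^2-\Sigma)+3\Sigma\bm\cdot\bm\big].
$$
Thus $|E'|\le CE$ and $E''\ge8[\tr(\Sigma^2-\Sigma)]$. Now \eqref{alg} gives $4E'-E''\le C[\mathcal D]\le CS$.
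\end{proof}

\begin{theorem}\label{global}
Let $s$ be admissible, $0\le\kappa<1$, $s+2\kappa<d$, and suppose that $s+\kappa$ is not an integer. Then for $\s\in\M$
$$
\int_0^\infty E_{s+\kappa}(r)\,\frac{dr}r\le C\int R^s\s\cdot R^{s+2\kappa}\s\,d\s.
$$
In particular, \eqref{wolff} holds for all admissible non-integer $s$.
\end{theorem}

\begin{proof}
By \eqref{spec}, Lemma \ref{symbol} and Lemma \ref{smooth} with $\f=1$, we have $\int V(y,r)\,dr/r\le CW(y)$. Integrate against $\s$ and use \eqref{three} and Lemma \ref{heat}(a).
\end{proof}

As a by-product, the theorem of \cite{ENV} extends to all admissible non-integer $s$: \emph{if $\mu\ne0$ and $\mathcal H^s(\supp\mu)<\infty$, then $R^s\mu$ is not essentially bounded in $\R^d$.} Otherwise, apply \eqref{wolff} to mollifications of $\mu$ and pass to the limit. We find that $\theta_\mu(x,r)\to0$ as $r\to0$ for $\mu$-a.e.\ $x$, and then $\mu$ vanishes on sets of finite $\mathcal H^s$ measure.

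We also need a version localized in scale. Let $\kappa=0$, $0<\la\le1/8$, $\rho_0\in\R$, and
$$
\f_0(\rho)=\frac1{1+e^{\la(\rho-\rho_0)}},\qquad b=\sqrt{\f_0(1-\f_0)}=\frac1{2\cosh\frac\la2(\rho-\rho_0)}.
$$
Let $\f$ be either $\f_0$ or $b^2$. With $\f$ and $\f'$ evaluated at $\log|y-x|$, define
\begin{align*}
W_\f(x)={}&\int\f^2\,\frac{u(y)-u(x)-(y-x)\cdot\nabla u(y)}{|y-x|^{s+1}}\,d\s(y)\\
&-\int\f\f'\,\frac{u(y)-u(x)-(y-x)\cdot\nabla u(x)}{|y-x|^{s+1}}\,d\s(y),\\
\mathcal I(x,r)={}&r^{-s-1/2}\iint_{B(x,r)\times B(x,r)}|y-z|^{1/2-s}\,d\s(y)\,d\s(z).
\end{align*}

\begin{lemma}\label{local}
For every $x$, with $r=e^\rho$ and constants independent of $\la$ and $\rho_0$,
$$
c\int\f^2V(x,r)\,d\rho\le W_\f(x)+C\la^2Z(x),\qquad Z(x):=\int b^2\big(\mathcal I(x,r)+|R^-_r\s(x)|^2\big)\,d\rho.
$$
\end{lemma}

\begin{proof}
With $g$ from \eqref{g}, we have $W_\f(x)=-\langle\f f,\partial_\rho(\f g)\rangle$. Therefore
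\begin{equation}\label{split}
W_\f(x)=\mathcal W(\f f)+\big\langle\partial_\rho(\f f),[\f,\mathcal U]f\big\rangle+\big\langle(\f f)_1,\ \f'\,\omega\cdot R^-_r\s(x)+[\f,\mathcal B]f\big\rangle.
\end{equation}
We claim that
\begin{equation}\label{err}
\|[\f,\mathcal U]f\|_{N+1}+\|[\f,\mathcal B]f\|_{N+1}+\|\f'\omega\cdot R_r^-\s(x)\|_{N+1}+\|\f'f\|_{-N-1}\le C\la Z(x)^{1/2}.
\end{equation}

First, $\|bf\|_{-N}^2\le CZ(x)$. To see this, split $bf$ by a partition of unity into pieces of unit length in $\rho$, and carry each piece to a fixed annulus in $\R^d$. The $H^{-N}$ norm is at most the $H^{-N+1/4}$ norm, and the Bessel kernel of order $2N-\frac12$ is at most $C|y-z|^{1/2-s}$. So the piece at $\rho=j$ contributes at most $Cb(j)^2\mathcal I(x,e^{j+1})$.

Next,
$$
\f_0(\rho)-\f_0(\rho')=-2\sinh\big(\tfrac\la2(\rho-\rho')\big)\,b(\rho)\,b(\rho').
$$
Hence $[\f_0,\mathcal U]=b\,\mathcal V\,b$, where $\mathcal V$ has, up to sign, the symbol $\tilde A_\ell(\tau+i\la/2)-\tilde A_\ell(\tau-i\la/2)$. By \eqref{deriv}, $\mathcal V$ maps $H^{-N}$ to $H^{N+1}$ with norm at most $C\la$. Multiplication by $b$ or $\f_0$ is uniformly bounded in each Sobolev space, and $[b^2,\mathcal U]=[\f_0,\mathcal U](1-\f_0)-\f_0[\f_0,\mathcal U]$. This bounds the first term of \eqref{err}, and the same argument bounds the second. For the last two, note that $\f'=\la b^2$ times a function with bounded derivatives, and that for $j\ge1$
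$$
|\partial_\rho^jR^-_r\s(x)|\le C_j\theta_\s(x,r)\le C_j'\,\mathcal I(x,r)^{1/2}.
$$

By Lemma \ref{symbol}, $\mathcal W(\f f)\ge c\|\partial_\rho(\f f)\|^2_{-N-1}+c\|(\f f)_1\|^2_{-N-1}$. So \eqref{split}, \eqref{err} and the Cauchy--Schwarz inequality give
$$
W_\f(x)\ge c\|\f\,\partial_\rho f\|^2_{-N-1}-C\la^2Z(x).
$$
It remains to apply Lemma \ref{smooth}.
\end{proof}

\section{The case of integer $s$}\label{sec3}

The first lemma is a standard inequality of Cotlar type (compare \cite{NTV}, \cite{EN}). We include a proof because we need constants that are uniform in $s$.

\begin{lemma}\label{cotlar}
For $\mu\in\M$, $x\in\R^d$ and $r>0$,
$$
|R^s\mu(x)|+|R^\pm_r\mu(x)|\le C\Big(\sup_{\supp\mu}|R^s\mu|+\theta_\mu\Big).
$$
\end{lemma}

\begin{proof}
It suffices to bound $R_r^+\mu$, since $R^+_r\mu\to R^s\mu$ as $r\to0$. Suppose first that $0<\mu(B(x,2r))\le2^{s+1}\mu(B(x,r))$. Take a cutoff $w$ with $1_{B(x,r)}\le w\le1_{B(x,2r)}$ and $|\nabla w|\le C/r$. Antisymmetry of the kernel gives $|\int wR^-_r\mu\,d\mu|\le C\theta_\mu\int w\,d\mu$. Since $|\nabla R_r^+\mu|\le C\theta_\mu/r$, we obtain the bound by averaging $R^+_r\mu=R^s\mu-R^-_r\mu$ against $w\,d\mu$.

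In general, let $2^jr$, $j\ge0$, be the first radius with this doubling property. For $i<j$ we have $\theta_\mu(x,2^{i+1}r)\ge2\theta_\mu(x,2^ir)$. Hence
$$
|R^+_r\mu(x)-R^+_{2^jr}\mu(x)|\le C\sum_{i\le j}\theta_\mu(x,2^ir)\le C\theta_\mu.\qedhere
$$
\end{proof}

For the rest of the section $n\le d-2$ is an admissible integer. The next lemma is the one that uses absolute continuity.

\begin{lemma}\label{decay}
Let $s\in[n,n+\frac12]$ be admissible. Let $\s\in\M$ be supported in $\bar B(0,4)$, with $\theta_\s\le1$. Suppose that $|R^s\s-H|\le\e\le1$ on $\supp\s$, where $\|H\|_{C^{1/2}(\bar B(0,4))}\le M$. Then
$$
E_s(r)\le C(\e+r^{\la/2}),\qquad r>0,
$$
where $\la>0$ and $C$ depend on $d,s,M$ and are locally uniform in $s$.
\end{lemma}

\begin{proof}
By Lemma \ref{cotlar}, all truncations of $R^s\s$ are bounded by $C$. For a smooth $w(\rho)$ with $w(+\infty)=0$ and $\int|w'|\le C$, let $R^w\s$ be the transform with the kernel $w(\log|z|)K_s(z)$. It is a superposition of truncations, so $|R^w\s|\le C$. Replacing $R^s\s$ by $H$ and symmetrizing, we get
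\begin{equation}\label{pair}
\Big|\int R^s\s\cdot R^w\s\,d\s\Big|\le C\e+C\iint\big|w(\log|y-z|)\big|\,|y-z|^{1/2-s}\,d\s(y)\,d\s(z).
\end{equation}

We apply Lemma \ref{local} with $\f=\f_0$ and integrate it against $\s$. As in \eqref{three}, the terms with $u(y)-u(x)$ cancel. So $\int W_\f\,d\s$ is the integral in \eqref{pair} with $w=\f^2+\f\f'$. Since $\f\le\min(1,e^{\la(\rho_0-\rho)})$, it is at most $C\e+C\min(1,e^{\la\rho_0})$.

Let $E=E_s$ and $\tilde E(r)=\int_0^\infty\min(t/r,r/t)^{1/2}E(t)\,dt/t$. By \eqref{E} and the Cauchy--Schwarz inequality,
$$
\int\mathcal I(x,r)\,d\s(x)\le C\int\theta_\s(y,r)\int_0^{4r}\Big(\frac tr\Big)^{1/2}\theta_\s(y,t)\,\frac{dt}t\,d\s(y)\le C\tilde E(r).
$$
Write $|R_r^-\s|^2=R^-_r\s\cdot R^s\s-R^-_r\s\cdot R_r^+\s$. The integral of the first product is at most $C\e+C\min(1,r^{1/2})$, by \eqref{pair}. We symmetrize the second, using
$$
|R_r^+\s(y)-R^+_r\s(z)|\le C|y-z|\int_r^\infty\theta_\s(y,t)\,\frac{dt}{t^2},\qquad|y-z|\le r.
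$$
Its integral is at most
$$
C\int\Big(\int_0^{2r}\frac tr\,\theta_\s(y,t)\frac{dt}t\Big)\Big(\int_r^\infty\frac rt\,\theta_\s(y,t)\frac{dt}t\Big)d\s(y)\le C\tilde E(r).
$$
Also $\int b^2\tilde E\,d\rho\le C\int b^2E\,d\rho$, because $|b'|\le b/16$. Altogether,
$$
\int\f^2S\,d\rho\le C\la^2\int b^2E\,d\rho+C_\la\big(\e+\min(1,e^{\la\rho_0})\big).
$$

Now multiply the inequality of Lemma \ref{heat}(b) by $\f^2$ and integrate by parts. There are no boundary terms, since $\s\in\M$ makes $E$ decay exponentially as $\rho\to\pm\infty$. We have $-4(\f^2)'-(\f^2)''\ge\la\f^2(1-\f)$. Thus
$$
\la\int\f^2(1-\f)E\,d\rho\le C\la^2\int b^2E\,d\rho+C_\la\big(\e+\min(1,e^{\la\rho_0})\big).
$$
Multiply by $e^{-\la|\rho_0-\rho_1|/2}$ and integrate in $\rho_0$. Both weights $\f^2(1-\f)$ and $b^2$ turn into functions comparable to $\la^{-1}e^{-\la|\rho-\rho_1|/2}$, with absolute constants. So the finite quantity $J=\int e^{-\la|\rho-\rho_1|/2}E\,d\rho$ satisfies
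$$
J\le C\la J+C_\la(\e+e^{\la\rho_1/2}).
$$
Fix $\la$ so small that $C\la\le1/2$. By \eqref{E}, $E(e^{\rho_1})\le CJ$, and the lemma follows.
\end{proof}

For an exact solution, any power decay of the density improves by itself.

\begin{lemma}\label{boot}
Let $\s$ be supported in $\bar B(0,4)$, with $\s(B(x,r))\le r^n$ for all $x,r$. Let $H$ be a vector field on $\bar B(0,5)$ that is H\"older continuous of every order less than $1$. Suppose that for all Lipschitz vector fields $X$
\begin{equation}\label{weak}
\frac12\iint K_n(z-y)\cdot(X(y)-X(z))\,d\s(y)\,d\s(z)=\int X\cdot H\,d\s.
\end{equation}
If $\int_0^\infty E_{n+\kappa}(r)\,dr/r$ is finite for some $\kappa>0$, then it is finite for all $\kappa\in(0,1)$.
\end{lemma}

\begin{proof}
Here $s=n$, and constants may depend on $H$. Fix $\kappa\in(0,1)$ and put $e(r)^2=E_{n+\kappa}(r)$, so that $\|\theta_\s(\cdot,r)\|_{L^2(\s)}\approx r^\kappa e(r)$. For $0<\delta\le1$ let $J(\delta)=\int_\delta^\infty e^2\,dr/r$.

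Let $\phi_\delta$ be a standard even mollifier supported in $B(0,\delta)$. Put $\s_\delta=\s*\phi_\delta$, $X=R^{n+2\kappa}\s_\delta$ and $X'=X*\phi_\delta$. The function $E_{n+\kappa}$ of $\s_\delta$ is comparable to $e(r)^2$ for $r\ge\delta$, and it is at most $C(r/\delta)^2e(\delta)^2$ for $r<\delta$. Its integral against $dr/r$ is therefore comparable to $J(\delta)$. By Theorem \ref{global},
\begin{equation}\label{b1}
cJ(\delta)\le\int X\cdot R^n\s_\delta\,d\s_\delta=\iint\mathcal L(y,z)\,d\s(y)\,d\s(z),
\end{equation}
where $\mathcal L(y,z)=\iint X(y+v)\cdot K_n(z+v'-y-v)\,\phi_\delta(v)\phi_\delta(v')\,dv\,dv'$.

We compare \eqref{b1} with \eqref{weak} for the field $X'$. Put
$$
X^*(y)=\int_\delta^\infty r^{-2\kappa}\theta_\s(y,r)\frac{dr}r,\qquad Y(y)=\int_0^\infty\min\Big(\frac r\delta,\frac\delta r\Big)\theta_\s(y,r)\frac{dr}r.
$$
Since $n+2\kappa<d$, we have $|X|+\delta|\nabla X'|\le CX^*(y)$ in $B(y,5\delta)$. On the set $|y-z|>4\delta$ we undo the symmetrization in \eqref{weak} and use
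$$
|\mathcal L(y,z)-K_n(z-y)\cdot X'(y)|\le C\delta|y-z|^{-n-1}X^*(y).
$$
On the set $|y-z|\le4\delta$ both integrands are at most $C\delta^{-1}|y-z|^{1-n}X^*(y)$. So the two double integrals differ by at most $C\int X^*Y\,d\s$. With $\alpha=\min(\kappa,1-\kappa)$, the inequalities of Minkowski and Cauchy--Schwarz give
$$
\int X^*Y\,d\s\le C\int_0^\infty\min\Big(\frac r\delta,\frac\delta r\Big)^\alpha e(r)^2\,\frac{dr}r.
$$

Let $\alpha'=(1+\kappa)/2$. The right side $\int X'\cdot H\,d\s$ of \eqref{weak} differs from $\int X\cdot H\,d\s_\delta$ by at most $C\delta^{\alpha'}\int X^*d\s\le CJ(\delta)^{1/2}$. By antisymmetry and the Cauchy--Schwarz inequality, as $\alpha'>\kappa$,
$$
\Big|\int X\cdot H\,d\s_\delta\Big|\le C\iint|y-z|^{\alpha'-n-2\kappa}\,d\s_\delta(y)\,d\s_\delta(z)\le CJ(\delta)^{1/2}.
$$
Collecting these estimates, we get
\begin{equation}\label{b2}
J(\delta)\le C+C\int_0^\infty\min\Big(\frac r\delta,\frac\delta r\Big)^\alpha e(r)^2\,\frac{dr}r,\qquad0<\delta\le1.
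\end{equation}

Let $0<\eta\le\alpha/2$, and suppose that the conclusion is known for $\kappa-\eta/2$. Then $M=\int_0^\infty\min(r,\delta_0)^\eta e^2\,dr/r$ is finite for $0<\delta_0\le1$. Integrating \eqref{b2} against $\eta\delta^{\eta-1}d\delta$ over $(0,\delta_0)$ gives $M\le C\delta_0^\eta+C\eta M$. If $C\eta\le1/2$, then $J(\delta_0)\le\delta_0^{-\eta}M\le2C$ for every $\delta_0$, so the conclusion holds for $\kappa$. The step $\eta$ is uniform for $\kappa$ in compact subsets of $(0,1)$. Hence we reach every $\kappa<1$.
\end{proof}

On the other hand, a solution cannot have dimension $m=n+1$ or more. The Hessians of potentials of distant positive masses lie in the closed convex cone
$$
\mathcal K=\{mA-(\tr A)I:\ A\ge0\},
$$
because $D^2k_n(z)=|z|^{-m}(m\,z\otimes z/|z|^2-I)$. A matrix in $\mathcal K$ has non-positive trace on every $m$-plane. All but at most $m$ of its eigenvalues are at most $-\tr A/(m+1)$.

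We shall use the following theorem \cite[Theorem 1.1]{APR}. \emph{If $w$ is locally integrable in an open subset of $\R^m$ and $\Delta w$ is a locally finite measure, then the absolutely continuous part of $\Delta w$ vanishes almost everywhere on $\{\nabla w=0\}$.}

\begin{lemma}\label{collapse}
Let $\s$ be a finite measure with compact support, let $\Omega$ be open, and let $h\in C^\infty(\Omega)$ satisfy $D^2h\in\mathcal K$. Suppose that for $\s$-a.e.\ $y\in\Omega$
\begin{equation}\label{hyp}
\s(B(y,r))=O(r^{m-\eta})\ \text{ as $r\to0$, for every }\eta>0,\qquad R^n\s(y)+\nabla h(y)=0.
\end{equation}
Then $\s(\Omega)=0$.
\end{lemma}

\begin{proof}
Otherwise, after an affine normalization, the unit cube $Q_0$ satisfies $\s(Q_0)=1$ and $\overline{3Q_0}\subset\Omega$. Adding to $h$ the potential of the part of $\s$ outside $3Q_0$, we may assume that $\s$ lives on $3Q_0$ and that $h$ is smooth near $\overline{2Q_0}$. Constants may now depend on $\s$ and $h$. We discard the null set where \eqref{hyp} fails.

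For $y\in Q_0$ let $Q_k(y)$ be the dyadic cube of side $2^{-k}$ containing $y$. Put
$$
a_k=2^{km}\s(3Q_k(y)),\quad b_k=2^{km}\s(Q_k(y)),\quad v_k=\sum_{j=0}^ka_j,\quad\tilde a_k=\sum_{j\ge0}2^{-|j-k|}a_j.
$$
Then $a_0\ge b_0=1$, and $a_j\le C(y,\eta)2^{\eta j}$ for every $\eta>0$. Let $\mathbb P_M$ and $\mathbb E_M$ refer to a pair $(y,k)$, where $y$ has the law $\s|_{Q_0}$ and $k$ is independent and uniform in $\{0,\dots,M-1\}$.

\emph{Step 1: flatness at most scales.} For $Q=Q_k(y)$ let $h_Q$ be the sum of $h$ and the potential of $\s|_{3Q_0\setminus3Q}$. Summing over the sets $3Q_j\setminus3Q_{j+1}$ and using \eqref{hyp}, we get
\begin{equation}\label{far}
\sup_{2Q}|D^3h_Q|\le C2^k\tilde a_k(y),\qquad|\nabla h_Q(y)|=|R^n(\s|_{3Q})(y)|\le C2^{-k}\tilde a_k(y).
\end{equation}
Let $H_Q=mA-(\tr A)I$ be the Hessian of $h_Q$ at the centre of $Q$. Then
$$
\tr A\ge c\sum_{j<k}(a_j-2^{-m}a_{j+1})\ge cv_k-Ca_k,
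$$
and by \eqref{far},
\begin{equation}\label{hess}
|H_Q(y-y')|\le C2^{-k}(\tilde a_k(y)+\tilde a_k(y')),\qquad y,y'\in Q.
\end{equation}
Let $L$ be a large integer, and call $(y,k)$ \emph{$L$-good} if $\tilde a_k\le2^{-L}v_k$. Note that $v_k$ is constant on $Q$. By \eqref{hess}, the $L$-good points of $Q$ lie within $C2^{-k-L}$ of an $m$-plane, parallel to the eigenvectors of the $m$ largest eigenvalues of $H_Q$.

The $\mathbb P_M$-probability of being $L$-good tends to $1$ as $M\to\infty$. Indeed, let $w_k=\sum_{j\ge0}2^{-|j-k|}v_j$. Then $w_k-w_{k-1}=\tilde a_k$ and $w_k\le3v_k+2\tilde a_k$. For each $y$,
$$
\sum_{k=1}^M\frac{\tilde a_k}{w_k}\le\log\frac{w_M}{w_0}=o(M),
$$
so the indices $k$ that are not $L$-good have density zero.

\emph{Step 2: the densities vary slowly.} Let $\Delta_k^L=\log_2(b_{k+L}/b_k)$. The $L$-good points of $Q$ meet at most $C2^{mL}$ cubes of side $2^{-k-L}$. So the integral of $2^{-\Delta^L_k}$ over these points is at most $C\s(Q)$. The integral over all of $Q$ is at most $2^{(d-m)L}\s(Q)$. By Step 1 and the Cauchy--Schwarz inequality, $\limsup_M\mathbb E_M(\Delta^L_k)_-\le C$. Moreover,
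$$
\mathbb E_M\Delta_k^L=\frac1M\sum_{i<L}\int_{Q_0}(\log_2b_{M+i}-\log_2b_i)\,d\s
$$
has non-positive upper limit, by \eqref{hyp} and Fatou's lemma. Consequently
\begin{equation}\label{slow}
\limsup_{M\to\infty}\mathbb E_M|\Delta^L_k|\le C_0,\qquad\text{with $C_0$ independent of $L$.}
\end{equation}

Set $b_j=1$ for $j<0$, so that always $b_{j+1}\le2^mb_j$. Fix $L_0\gg C_0$. Apply the Hardy--Littlewood maximal inequality to the sequence $|\Delta^{L_0}_i|$, $i<2M$, along each residue class modulo $L_0$. By \eqref{slow}, for large $M$ and with probability at least $0.95$,
$$
b_j\le C2^{|j-k|/4}b_k\qquad\text{for all }0\le j<2M.
$$
Since $\int_{Q_0}a_j/b_j\,d\s\le C$, Chebyshev's inequality shows that with probability at least $0.95$ we have $a_j\le C2^{|j-k|/4}b_j$ for all $j\ge0$. For $j\ge2M$ we use instead $a_j\le C(y)2^{j/10}$ and the bound $b_k\ge c2^{-k/4}$, which is the case $j=0$ above.

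Thus there is $K$ such that, for each large $L$ and all large $M$, the following hold with probability at least $1/2$:
\begin{equation}\label{good}
(y,k)\text{ is $L$-good},\qquad b_{k+L}\le Kb_k,\qquad a_j\le K2^{|j-k|/2}b_k\ \text{ for all }j\ge0.
\end{equation}
So there are a cube $Q$ of some generation $k$ and a compact set $F\subset Q$, with $\s(F)\ge\s(Q)/3$, on which \eqref{good} holds.

\emph{Step 3: the limit $L\to\infty$.} Map $Q$ onto $Q_0$ and divide the measure by $\s(Q)$. Then $\s|_{3Q}$, $F$, $h_Q$ and $H_Q$ become $\s^L$, $F^L$, $h^L$ and $H^L$. By \eqref{far} and \eqref{good}, the masses of the $\s^L$ are bounded, $|D^3h^L|\le C$ on $2Q_0$, and for $y\in F^L$
\begin{equation}\label{resc}
\s^L(B(y,r))\le Cr^{m-1/2}\ \ (r>0),\qquad R^n\s^L(y)+\nabla h^L(y)=0.
\end{equation}
Pick $y^L\in F^L$. Let $e_i^L$ be orthonormal eigenvectors of $H^L$, with decreasing eigenvalues $\la_i^L$. Along a subsequence, $\s^L\to\s^\infty$ and $\s^L|_{F^L}\to\nu$ weakly, $F^L\to F^\infty$ in the Hausdorff metric, and the $y^L$ and $e^L_i$ converge.

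By Step 1, $F^\infty$ lies in the $m$-plane $\Pi$ through $\lim y^L$ that is parallel to the limits of $e^L_1,\dots,e_m^L$. A ball of radius $r\ge2^{-L}$ meets $F^L$ in at most $C(2^Lr)^m$ dyadic cubes of side $2^{-L}$. By \eqref{good}, each has mass at most $K2^{-mL}$. Hence $\nu$ is a non-zero measure on $F^\infty$ with bounded density on $\Pi$. In particular $F^\infty$ spans $\Pi$. Since $|H^L(y-y^L)|\le C$ on $F^L$ by \eqref{hess}, the numbers $\la^L_1,\dots,\la^L_m$ stay bounded.

It follows that the functions
$$
h^L(y)-h^L(y^L)-\frac12\sum_{i>m}\la^L_i\big((y-y^L)\cdot e_i^L\big)^2
$$
are bounded in $C^3(2Q_0)$. A subsequence converges in $C^2$ to a function $g$. The subtracted terms do not affect derivatives in the directions $e_1^L,\dots,e^L_m$. Since $D^2h^L\in\mathcal K$, the restriction of $g$ to $\Pi$ is superharmonic. By the growth bound in \eqref{resc}, the tangential part of the equation there passes to the limit. So $w=(U^n_{\s^\infty}+g)|_\Pi$ satisfies $\nabla w=0$ almost everywhere on $F^\infty$.

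On $\Pi$, the function $k_n(\cdot-z)$ is superharmonic for every $z$. For $z\in\Pi$ it is a positive multiple of the fundamental solution of $-\Delta$. Hence $-\Delta w\ge c\nu$ in a neighbourhood of $F^\infty$ in $\Pi$. This contradicts the theorem quoted from \cite{APR}.
\end{proof}

We can now prove the maximum principle.

\begin{theorem}\label{main}
Let $n$ be an integer with $1\le n\le d-2$ and $(n-3)(d-n-3)<8$. There are $\eta>0$ and $C$, depending only on $d$, such that \eqref{mp} holds for all $s\in[n,n+\eta]$ and all $\mu\in\M$.
\end{theorem}

\begin{proof}
The plan is as follows. A sequence of counterexamples has a non-zero limit that solves \eqref{weak}. Lemma \ref{decay} gives this limit some decay of density, Lemma \ref{boot} raises its dimension to $n+1$, and Lemma \ref{collapse} rules this out.

Suppose the theorem fails. By Lemma \ref{cotlar}, after translating, dilating and multiplying by constants, we find $s_j\ge n$ with $s_j\to n$ and $\mu_j\in\M$ such that
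$$
\mu_j(B(x,r))\le r^{s_j}\ \text{ for all }x,r,\qquad\mu_j(B(0,1))\ge\tfrac12,\qquad\e_j:=\sup_{\supp\mu_j}|R^{s_j}\mu_j|\to0.
$$
Take a smooth $\zeta$ with $1_{B(0,3)}\le\zeta\le1_{B(0,4)}$. Put $\s_j=\zeta\mu_j$ and
$$
H_j(y)=R^{s_j}\s_j(y)-\zeta(y)R^{s_j}\mu_j(y)=\int(\zeta(z)-\zeta(y))K_{s_j}(z-y)\,d\mu_j(z).
$$
Then $|R^{s_j}\s_j-H_j|\le\e_j$ on $\supp\s_j$.

For $y\in\bar B(0,5)$, split the kernel with the cutoff $\psi(\log(|z-y|/30))$. The far part of $H_j$ is $-\zeta R^+_{30}\mu_j$, which is bounded by Lemma \ref{cotlar} and uniformly Lipschitz. The kernel of the near part is at most $C|z-y|^{1-s_j}$, and its gradient in $y$ is at most $C|z-y|^{-s_j}$. So the $H_j$ are uniformly bounded on $\bar B(0,5)$, with modulus of continuity $Ct\log(2+1/t)$.

Pass to a subsequence along which $\s_j\to\s$ weakly and $H_j\to H$ uniformly. Then $\s(\bar B(0,1))\ge1/2$ and $\s(B(x,r))\le r^n$. The measures $\s_j$ satisfy \eqref{weak} with $K_{s_j}$ and $H_j$, up to an error $O(\e_j)$. The region $|y-z|<r$ contributes $O(r)$, uniformly in $j$. Hence $\s$ satisfies \eqref{weak}.

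By Lemma \ref{decay}, $E_{s_j}(r)\le C(\e_j+r^{\la/2})$ for $\s_j$. So $E_n(r)\le Cr^{\la/2}$ for $\s$, and Lemma \ref{boot} applies. By \eqref{E}, for every $\kappa<1$ and $\s$-a.e.\ $y$ we have $\s(B(y,r))=O(r^{n+\kappa})$. Also $\iint|y-z|^{-n}d\s\,d\s<\infty$, so \eqref{weak} says that $R^n\s=H$ $\s$-almost everywhere.

In $\Omega=B(0,2)$ we have $H_j=-\nabla h_j$, where $h_j$ is the potential of $(1-\zeta)\mu_j$. Its Hessian has the form $(s_j+1)A-(\tr A)I$ with $A\ge0$, and all its derivatives of order at least two are bounded uniformly in $j$. Thus $H=-\nabla h$ in $\Omega$, with $h$ smooth and $D^2h\in\mathcal K$. Lemma \ref{collapse} gives $\s(\Omega)=0$, a contradiction.
\end{proof}

\section{The case of non-integer $s$}\label{sec4}

For $\mu\in\M$, $\mu\ne0$, let
$$
\operatorname{Lip}_\mu=\sup\Big\{\frac{|U^s_\mu(x)-U^s_\mu(y)|}{|x-y|}:\ x,y\in\supp\mu,\ x\ne y\Big\}.
$$
The support of $\mu$ is the closure of its interior, so $\sup_{\supp\mu}|R^s\mu|\le\operatorname{Lip}_\mu$.

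\begin{theorem}\label{lip}
Let $s$ be admissible and non-integer. Then for $\mu\in\M$, $\mu\ne0$,
$$
\sup_{x\in\R^d}|R^s\mu(x)|\le C\operatorname{Lip}_\mu.
$$
In particular, if any two points $x,y\in\supp\mu$ are joined in $\supp\mu$ by a curve of length at most $A|x-y|$, then \eqref{mp} holds with the constant $CA$.
\end{theorem}

\begin{proof}
Normalize $\mu$ so that $\theta_\mu=1$ and $\mu(B(0,1))\ge1/2$. By Lemma \ref{cotlar} it suffices to show that $\e=\operatorname{Lip}_\mu\ge c$. We may assume $\e\le1$.

Apply Lemma \ref{local} to $\s=\mu$, with $\f=b^2$ and $\rho_0=0$. For $x\in\supp\mu$, both numerators in the definition of $W_\f(x)$ are at most $2\e|y-x|$. Hence $|W_\f(x)|\le C\e/\la$. We have $\mathcal I\le C$, and $|R_r^-\mu|\le C$ by Lemma \ref{cotlar}, so $Z(x)\le C/\la$. Therefore
\begin{equation}\label{up}
\int_1^2V(x,r)\,dr\le C(\e/\la+\la),\qquad x\in\supp\mu.
\end{equation}

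If $x\in B(0,1)$ and $1\le r\le2$, then $G(x,r)\ge c$, and the integral in Lemma \ref{heat}(a) is at least $c$. Its integrand is at most $Ce^{-c|y|^2}$. So for a large constant $M$ the part with $|y|<M$ is at least $c/2$. Integrating in $x$ and $r$, we get
$$
\int_{B(0,M)}\int_1^2V(y,r)\,dr\,d\mu(y)\ge c.
$$
Together with \eqref{up}, this gives $c\le C(\e/\la+\la)$. Choosing $\la$ small, we conclude that $\e\ge c$. The last assertion follows by integrating $\nabla U^s_\mu$ along the curves.
\end{proof}

\section{An example}\label{sec5}

The interval in Theorem \ref{main} cannot be made two-sided with a uniform constant.

\begin{proposition}
Let $n$ be an integer with $1\le n\le d-1$. The best constant in \eqref{mp} tends to infinity as $s\uparrow n$.
\end{proposition}

\begin{proof}
Let $\Pi$ be an $n$-plane through $0$. For large $M$ let $\nu=\varrho\,\mathcal H^n|_\Pi$, where $\varrho(x)=\psi(M^{-1}\log|x|-1)$. For $x\in\Pi\setminus\{0\}$, by the oddness of $K_n$, the principal value of $R^n\nu(x)$ equals
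$$
\int_\Pi\big(K_n(z-x)-K_n(z)1_{\{|z|>|x|\}}\big)(\varrho(z)-\varrho(x))\,d\mathcal H^n(z).
$$
Since $|\varrho(z)-\varrho(x)|\le CM^{-1}\big|\log(|z|/|x|)\big|$, this is at most $C/M$. At $x=0$ the principal value is zero. As $\varrho$ is Lipschitz, we also have $|R^s\nu|\le2C/M$ on $\supp\nu$ for all $s<n$ close enough to $n$.

At a unit vector orthogonal to $\Pi$, the normal component of $R^s\nu$ has modulus at least $c$, independently of $M$. For $s<n$ the function $R^s\nu$ is continuous in $\R^d$. So a fine mollification of $\nu$ belongs to $\M$ and shows that the constant in \eqref{mp} is at least $cM$.
\end{proof}

\medskip
\noindent{\bf Remark.} Two parts of Conjecture \ref{conj} are left open.

The first concerns non-integer $s\in(1,d-1)$ outside the intervals of Theorem \ref{main}. The proof of Lemma \ref{boot} stops when $s+\kappa$ reaches the next integer, and this happens before $\kappa=1$. For admissible $s$, Theorem \ref{lip} reduces the conjecture to the estimate $\operatorname{Lip}_\mu\le C\sup_{\supp\mu}|R^s\mu|$, which we have not proved.

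The second concerns the values of $s$ that violate \eqref{adm}, which exist only for $d\ge12$. Here the method itself needs a change, since Lemma \ref{symbol} is false for $d=12$, $s=6$. In that case, for $\ell=\kappa=0$ and $t\to0$,
$$
\frac{\Phi-\pi}t\ \to\ 2\Psi(3)-\Psi(3/2)-\Psi(13/2)=0.016\ldots>0.
$$

\end{document}
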